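\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hmargin=3cm,vmargin=30mm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cQ{\mathcal{Q}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\Vol{\operatorname{Vol}}
\def\ess{\mathrm{ess}}
\def\eps{\varepsilon}

\begin{document}

\title[Lyapunov exponents and number of poles]{Lyapunov exponents of loci of quadratic differentials with many poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 30F60, 32G15; Secondary: 37H15, 60J27}

\begin{abstract}
In fixed positive genus, the top Lyapunov exponent of the Hodge bundle over a stratum $\cQ(m_1,\dots,m_n)$ is comparable to $(\sum m_i^2)^{-1/2}$. This proves the Grivaux--Hubert conjecture for all strata, with the rate predicted by Fougeron. The upper bound extends to all loci of branched covers of strata, uniformly in the degree.
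\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_g$ of an invariant locus of quadratic differentials\footnote{These are the nonnegative exponents of the bundle with fiber $H^1(X,\R)$, often written $\lambda_i^+$.} measure how fast leaves wind in homology (\cite{Zo}, \cite{Fo}). Their sum is given by the formula of Eskin, Kontsevich and Zorich \cite{EKZ}. When there are many poles, the two terms of this formula are large and of opposite signs, and the size of the exponents cannot be read from it.

\par\medskip
Grivaux and Hubert \cite{GH} built invariant loci on which all exponents vanish, by covering strata of genus zero, and showed that this requires at least $\max(2g-2,2)$ poles. Their explanation is that a leaf passing near a pole turns back. They conjectured that the exponents tend to zero when the number $p$ of poles tends to infinity (see \cite{Fou}). For arbitrary loci this fails: an unramified cover of a torus has more poles than the torus and the same exponent \cite{DZ}. Fougeron \cite{Fou} then conjectured, on numerical grounds, that $\lambda_1=O(1/\sqrt p)$ for the strata of any fixed genus.

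\par\medskip
Two cases were known. If some zero has order $m_1\geq 2g$, Fougeron proved that $\lambda_1+\dots+\lambda_g\leq g(3g-1)/(m_1+2)$, following a computation of Chen and M\"oller in genus one \cite{CM}. If all zeros are simple, Chen, M\"oller and Sauvaget \cite{CMS} found the exact asymptotics of the sum by intersection theory. Neither result gives any decay when, for instance, all zeros are double. We determine the order of magnitude for every stratum. For $m=(m_1,\dots,m_n)$, where poles are listed as entries $-1$, put
\[
\sigma(m)=\sqrt{m_1^2+\dots+m_n^2}\ \geq\ \sqrt p .
\]

\begin{theorem}\label{thm:strata}
For every $g\geq1$ there are constants $c_g,C_g>0$ such that, on every connected component of every stratum $\cQ(m)$ of genus $g$,
\[
\frac{c_g}{\sigma(m)}\leq\lambda_1\leq\frac{C_g}{\sigma(m)}\cdot
\]
In particular Fougeron's conjecture holds.
\end{theorem}

The upper bound survives under coverings if the poles are counted on the base. A \emph{locus of covers} of $\cQ(m)$ is a connected component of the space of covers $\pi\colon(Y,\pi^*q)\to(X,q)$ of a given degree, where $(X,q)$ ranges over $\cQ(m)$ and $\pi$ is unramified outside the singularities of $q$ and a given number of freely moving marked points.

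\begin{theorem}\label{thm:covers}
For every $g\geq 1$ there is a constant $C'_g$ such that $\lambda_1\leq C'_g/\sigma(m)$ on every locus of covers of a stratum $\cQ(m)$ for which $Y$ has genus $g$, whatever the degree and the branching.
\end{theorem}

If the base has positive genus, Theorem \ref{thm:strata} gives a matching lower bound. If it has genus zero, the loci of \cite{GH} show that there is none. Theorem \ref{thm:covers} implies that $\lambda_1=O(\mathrm{rank}^{-1/2})$ for loci of covers of fixed genus. We do not know whether this holds for all invariant loci.

\par\medskip
The formula of \cite{EKZ}, together with Goujard's formula for Siegel--Veech constants \cite{Go}, gives a recursion between volumes of strata. It was used in genus zero by Athreya, Eskin and Zorich \cite{AEZ}, and for strata with one large zero by Rafi and Zorich \cite{RZ}. In both cases the exponents were known beforehand to be negligible. Here they are the unknown. We read the recursion as a Poisson equation for a Markov chain on strata, with the exponents in the source term. A refinement of Fougeron's inequality bounds this source by a discrete gradient of the solution. We close the loop with a gradient estimate, which rests on an exact commutation relation.

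\section{Background material}

\subsection{Signatures and volumes}$ $\par
A \emph{signature} of genus $g$ is a finite family $m=(m_i)_{i\in I}$ of nonzero integers $m_i\geq-1$ with sum $4g-4$. Functions of signatures are always invariant under relabelling. We write $m(S)=\sum_{i\in S}m_i$, we denote by $p$ the number of poles, and we put
\[
n=|I|,\qquad d=2g-2+n,\qquad \nu=\sum_{i\in I}\Bigl(\frac1{m_i+2}-\frac12\Bigr),\qquad a=\frac\nu n\cdot
\]
The stratum $\cQ(m)$ consists of the differentials with labelled singularities of orders $m_i$ which are not global squares. Its dimension is $d$.

\par\medskip
The positive constants $c$, $C$, and those implied by $O$ and $\asymp$, depend only on the genus. A signature is \emph{large} if $\sigma\geq\sigma_0$ and \emph{small} otherwise, where $\sigma_0=\sigma_0(g)$ is taken as large as needed. There are finitely many small signatures. Since $\sqrt n\leq\sigma\leq 2p+4g-4$, $n\leq 2p+4g-4$ and $\nu\geq(p-2g+2)/3$, large signatures satisfy
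\[
p\asymp n\asymp d,\qquad \sigma=O(n),\qquad 1/7\leq a\leq 1/2,\qquad \nu>g-1 .
\]
Their strata are nonempty and connected. Indeed, once the curve and the zeros are chosen, the poles form a reduced member of a very ample linear system, whose monodromy is the full symmetric group.

\par\medskip
Masur--Veech volumes are normalized as in \cite{AEZ} and \cite{Go}. Put
\[
v(j)=\pi^j\int_0^\pi\sin^{j+1}x\,dx,\qquad w(m)=\frac{\Vol\cQ(m)}{\prod_i v(m_i)}\cdot
\]
We have $v(j+1)\asymp v(j)$ and $(j+1)v(j)=\pi^2j\,v(j-2)$. Marking a regular point doubles the volume, and $v(0)=2$, so it does not change $w$. In genus zero, $w=2\pi^2$ by \cite[Thm.~1.1]{AEZ}.

\subsection{Lyapunov exponents and cylinders}\label{ss:cyl}$ $\par
Let $g\geq1$, fix an ergodic $\mathrm{SL}(2,\R)$-invariant probability measure on surfaces of area one, and put $L=\lambda_1+\dots+\lambda_g$. By the Kontsevich--Forni formula \cite{Fo}, $L$ is the integral of a bounded continuous function which does not depend on the measure.

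\par\medskip
A cylinder is \emph{essential} if its core curve is not null-homotopic in the compact surface. Otherwise the core curve bounds a disc, and the \emph{type} of the cylinder is the set $S$ of singularities in this disc. By Gauss--Bonnet, $m(S)=-2$. Let $\delta_{\ess}$ and $\delta_S$ be $2\pi^2$ times the area Siegel--Veech constants of the essential cylinders and of the cylinders of type $S$. By the Siegel--Veech formula \cite{Ve2}, each of them is $2\pi$ times the mean total area of the corresponding cylinders of circumference less than $1$. Marked points, when present, count as singularities of order zero.

\par\medskip
For a stratum, \cite[Thm.~2]{EKZ} states that $L=\frac1{24}\sum\frac{m_i(m_i+4)}{m_i+2}+\frac{\pi^2}3c_{\mathrm{area}}$. In our notation,
\begin{equation}\label{eq:EKZ}
6L=g-1-\nu+\sum_S\delta_S+\delta_{\ess}.
\end{equation}

Consider now a Teichm\"uller curve. After passing to a finite cover, it is a curve $\mathbb H/\Gamma$ of Euler characteristic $-\chi$, the singularities are sections, and the monodromy at each cusp is a product of Dehn twists in cylinders. Veech's count \cite{Ve1} says that $\chi\delta_S$ (resp.\ $\chi\delta_{\ess}$) is the number of these twists, over all cusps, which occur in cylinders of type $S$ (resp.\ in essential cylinders). These numbers are the degrees of the corresponding boundary divisors of $\overline{\mathcal M}_{g,n}$. By \cite[Prop.~4.2]{CM}, the Hodge class $\lambda$ and the cotangent classes $\psi_i$ satisfy
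\begin{equation}\label{eq:degrees}
\deg\lambda=\frac{\chi L}2,\qquad\deg\psi_i=\frac\chi{m_i+2}\cdot
\end{equation}

\subsection{Configurations}\label{ss:conf}$ $\par
On almost every surface of a stratum, each cylinder is bounded by saddle connections from one of the configurations of Masur and Zorich \cite{MZ}. Cutting along a configuration gives cylinders, other pieces with trivial holonomy (denoted by $\oplus$), and pieces with nontrivial holonomy (denoted by $\ominus$). When the boundary is contracted, a piece $\oplus$ becomes a translation surface of positive genus. A piece $\ominus$ becomes a half-translation surface with one distinguished point, possibly regular, for each boundary component.

The number of pieces is bounded in terms of $g$. By \cite[Thm.~2]{MZ}, either there is no piece $\ominus$, which is impossible for a large signature, or the dual graph is one of the following:
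\begin{enumerate}
\item[(a)] a chain with a vertex $\ominus$ at each end;
\item[(b)] a cycle through one vertex $\ominus$;
\item[(c)] a chain joining a vertex $\ominus$ to a cycle.
\end{enumerate}
All other vertices are cylinders or pieces $\oplus$.

\par\medskip
Let $\cQ_j$, of dimension $d_j$, be the strata of the pieces $\ominus$, with their distinguished points. Goujard's formula \cite[Thm.~1 and (19)]{Go} gives the contribution of a configuration:
\begin{equation}\label{eq:Goujard}
2\pi^2c_{\mathrm{area}}=M\,\frac{\prod_j(d_j-1)!\,\Vol\cQ_j}{(d-1)!\,\Vol\cQ(m)}\cdot
\end{equation}
Here $M$ is explicit. It is the product of the cone angles at the distinguished points and of a factor $\asymp1$, in which we have absorbed the symmetries and the volumes of the pieces $\oplus$. The formula also applies when a piece $\ominus$ contains a marked point.

\par\medskip
We need the exact value of $M$ for two configurations, in which a cylinder of type $S$ is attached along a loop at a zero $b\notin S$ to a piece $\ominus$ of genus $g$. In a \emph{pocket}, $S$ consists of two poles on the other boundary, and $M=\pi^2m_b$. In a \emph{dumbbell}, the other boundary is a loop at a zero $b'\in S$ which bounds a piece $\ominus$ of genus zero, and $M=\pi^2m_bm_{b'}/2$. These values were found in \cite[\S4]{AEZ} for $g=0$. By \cite{Go} they hold in any genus, up to symmetry factors which are trivial when the piece of genus $g$ has a large signature. In genus zero there are no other cylinders, and those which separate $S$ from $I\setminus S$ give
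\begin{equation}\label{eq:genus0}
\delta_S=\frac{(|S|-2)!\,(n-|S|-2)!}{(n-3)!}\qquad(m(S)=-2).
\end{equation}

\section{A Markov chain on signatures}

This section is combinatorial. The genus $g\geq1$ is fixed.

\begin{definition}
A \emph{move} from $m$ is a pair $e=(S,b)$, where $S\subset I$ satisfies $m(S)=-2$ and $b\in I\setminus S$ is a zero. The signature $m^e$ is obtained by erasing $S$, lowering $m_b$ by $2$, and erasing $b$ if its order becomes $0$. The \emph{rate} of the move is
\[
r_e=(m_b+1)\,(|S|-2)!\,\frac{(d-|S|-1)!}{(d-1)!}\cdot
\]
\end{definition}

Moves preserve the genus and decrease $\sigma$. For a function $f$ of signatures and $i\in I$, put
\begin{align*}
\cA f(m)&=\sum_er_ef(m^e)-(\nu-g+1)f(m),\\
\nabla_if(m)&=\frac{f(m)}{m_i+2}-\sum_{e\,:\,i\in S}r_ef(m^e).
\end{align*}
The aim of the section is the following estimate.

\begin{proposition}\label{prop:key}
Let $f$ vanish on small signatures, and let $s>0$. Assume that $|\cA f|\leq\sigma^{g-3/4}$ on all signatures with $\sigma\leq s$. Then, on these signatures,
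\[
|f|\leq C\sigma^g\qquad\text{and}\qquad|\nabla_if|\leq C\sigma^{g-1}\quad\text{for every pole } i,
\]
where $C$ does not depend on $s$.
\end{proposition}

\subsection{Generating series}$ $\par
We use formal series in variables $t_j$, $j\geq-1$, and write $\partial_j=\partial/\partial t_j$. For a finite family $(m_l)_{l\in K}$ of integers $\geq-1$, zero being allowed, put $[K]F=(\prod_{l\in K}\partial_{m_l})F(0)$. Then $[K](FG)=\sum_{T\subset K}[T]F\cdot[K\setminus T]G$. Define $u$, $\Delta$ and $U$ by
\[
u=\sum_jt_ju^{j+1},\qquad\Delta=1-\sum_j(j+1)t_ju^j,\qquad U=\sum_j\frac{t_ju^{j+2}}{j+2}-\frac{u^2}2\cdot
\]
We have $\partial_ju=u^{j+1}/\Delta$ and $\partial_jU=u^{j+2}/(j+2)$. By Lagrange inversion, $[K](u^k/\Delta)$ and $[K]u^k$ vanish unless $m(K)=-k$, in which case
\begin{equation}\label{eq:Lagrange}
[K]\frac{u^k}\Delta=|K|!\quad(k\geq0),\qquad[K]u^k=k\,(|K|-1)!\quad(k\geq1).
\end{equation}
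Hence $[K]U$ equals $(|K|-2)!$ if $m(K)=-2$, and vanishes otherwise.

\par\medskip
The next statement is a form of the birthday problem. Related bounds control heights in random trees with given degrees, see \cite{ABHK}.

\begin{proposition}\label{prop:birthday}
If $k,k'\geq0$ and $m(K)=-k-k'$, then
\[
\sum_{\substack{T\subset K\\ m(T)=-k}}\frac{|T|!\,|K\setminus T|!}{(|K|+1)!}=\int_0^1\prod_{l\in K}(1+m_lx)\,dx\leq2\Bigl(\sum_{m_l>0}m_l^2\Bigr)^{-1/2}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:Lagrange}, the sum of the numerators is $[K](u^{k+k'}/\Delta^2)$. Expanding one factor $1/\Delta$ as a geometric series in $\sum(j+1)t_ju^j$ and using \eqref{eq:Lagrange} again, we find
\[
\sum_{H\subset K}|H|!\,|K\setminus H|!\prod_{l\in H}(m_l+1)=(|K|+1)!\int_0^1\prod_{l\in K}\bigl(1-x+(m_l+1)x\bigr)\,dx .
\]
This proves the equality. Let $\vartheta(y)=y-\log(1+y)\geq0$ and $s^2=\sum_{m_l>0}m_l^2$. As $m(K)\leq0$, the integrand is at most $\exp(-\sum_{m_l>0}\vartheta(m_lx))$. As $\vartheta(y)/y^2$ is decreasing, this is at most $e^{-\vartheta(sx)}=(1+sx)e^{-sx}$, whose integral over $\R_+$ is $2/s$.
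\end{proof}

\begin{corollary}\label{cor:beta}
Assume that $m(K)=-2$. For $S\subset K$ with $m(S)=-2$, put $\beta_S=(|S|-2)!\,|K\setminus S|!/(|K|-1)!$. Then, for $i\neq j$,
\[
\sum_{S\ni i}\beta_S=\frac1{m_i+2},\qquad\sum_{S\ni i,j}\beta_S\leq4\Bigl(\sum_{l\in K}m_l^2\Bigr)^{-1/2}.
\]
\end{corollary}

\begin{proof}
For the equality, apply $[K\setminus\{i\}]$ to the product of $u^{m_i+2}$ and $1/\Delta$. Let $s^2=\sum_Km_l^2$. If $m_i+2$ or $m_j+2$ is at least $s/4$, the inequality follows from the equality. Otherwise, since $s^2\leq2+2\sum_{m_l>0}m_l^2$, the zeros other than $i,j$ have $\sum m_l^2\geq s^2/4$. We then apply Proposition \ref{prop:birthday} to $K\setminus\{i,j\}$.
\end{proof}

\subsection{The rates}$ $\par
Put $\tau_i=2/(m_i+2)$. All sums below are over moves $e=(S,b)$.

\begin{proposition}\label{prop:rates}
For a large signature and $i\neq j$ in $I$:
\begin{enumerate}
\item[(i)] $\sum_{i,j\in S}r_e=O(1/\sigma)$;
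\item[(ii)] $\sum_{i\in S}r_e=1/(m_i+2)+O(1/\sigma)$;
\item[(iii)] $\sum_er_e=\nu-g+1+2ga+O(1/\sigma)$;
\item[(iv)] $\sum_{b=i}r_e=(m_i+1)\bigl(a+O(1/\sigma)\bigr)$;
\item[(v)] $\sum_{i\in S,\,b=j}r_e\tau_j=O(1/\sigma)$;
\item[(vi)] $\sum_{i\in S}r_e\tau_b=(1-2a)/(m_i+2)+O(1/\sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Add to $I$ a set $J$ of $4g-2$ new poles. The family $K=I\sqcup J$ has sum $-2$ and cardinal $\tilde n=d+2g$, so Corollary \ref{cor:beta} applies to it. For $S\subset I$ with $m(S)=-2$ and $|S|=k$, we have $\sum_{b\in I\setminus S}(m_b+1)=\tilde n-k$. Hence $r_S:=\sum_br_{(S,b)}$ satisfies
\begin{equation}\label{eq:rS}
r_{(S,b)}=\frac{m_b+1}{\tilde n-k}\,r_S,\qquad r_S=\beta_S\prod_{l=0}^{2g-1}\Bigl(1-\frac k{d+l}\Bigr)^{-1}.
\end{equation}
We put $r_S=0$ if $S$ meets $J$.

\par\smallskip
(i) Since $d\geq n>k$, we have $r_S\leq C(k-2)!\,(n-k)!/(n-1)!$. Permute the poles of $K\setminus\{i,j\}$ uniformly at random. A set $S\subset K$ of cardinal $k\leq n$ containing $i$ and $j$ is sent into $I$ with probability at most $Cn^{-|J|}(\tilde n-k)!/(n-k)!$. Averaging over permutations gives $\sum_{S\ni i,j}r_S\leq C\sum_{S\ni i,j}\beta_S=O(1/\sigma)$.

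Summing over $j$, and then over $i$, we obtain for $r_S$ as well as for $\beta_S$
\begin{equation}\label{eq:moments}
\sum_{S\ni i}r_S\frac{|S|}n=O(1/\sigma),\qquad\sum_Sr_S\frac{|S|^2}{n^2}=O(1/\sigma).
\end{equation}
In particular, the sets with $|S|>n/2$ contribute $O(1/\sigma)$ to all the sums that follow.

\par\smallskip
(ii), (iii) For $S\subset K$ with $|S|\leq n/2$, formula \eqref{eq:rS} gives
\[
\frac{r_S}{\beta_S}=1+\frac{2g|S|}n-|S\cap J|+O\Bigl(\frac{|S|^2}{n^2}+\frac{|S|\,|S\cap J|}n+\binom{|S\cap J|}2\Bigr).
\]
Together with Corollary \ref{cor:beta} and \eqref{eq:moments}, this proves (ii). The corollary also gives $\sum\beta_S|S|=\nu+n/2+O(1)$ and $\sum\beta_S|S\cap J|=4g-2$. Since $m(S)=-2$, it gives
\[
\sum_S\beta_S=-\frac12\sum_{i\in K}\frac{m_i}{m_i+2}=\nu+2g-1 .
\]
Adding up yields (iii).

\par\smallskip
(iv), (v) For $|S|\leq n/2$ we have $r_{(S,b)}=(m_b+1)\,r_S\,(1/n+O(|S|/n^2))$. Moreover $\sum_{S\not\ni i}r_S=\nu+O(1)$, $\sum_{S\ni i}r_S=O(1)$ and $\sum r_S|S|=O(n)$. Both claims follow.

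\par\smallskip
(vi) The numbers $(m_l+1)\tau_l$, $l\in I$, lie in $[0,2]$ and their sum is $n(1-2a)$. Thus $\sum_br_{(S,b)}\tau_b=r_S\,(1-2a+O(|S|/n))$, and we conclude by (ii) and \eqref{eq:moments}.
\end{proof}

Since $|S|-1=\frac12\sum_{i\in S}(m_i+2)$, statements (ii) and (vi) give, up to errors $O(1/\sigma)$,
\begin{equation}\label{eq:star}
\sum_er_e\frac{|S|}d=a+\frac12,\quad\sum_er_e\frac{|S|-1}d=\frac12,\quad\sum_er_e\tau_b\frac{|S|-1}d=\frac12-a .
\end{equation}

\subsection{A commutation relation}$ $\par
A \emph{weight} $x$ on $m$ consists of nonnegative numbers $(x_i)_{i\in I}$ and $x_*$, such that all poles have the same weight. The index $*$ stands for a regular point. Put
\begin{align*}
x(S)&=\sum_{i\in S}x_i+\frac{|S|-1}d\,x_*,\\
\nabla f(m,x)&=\Bigl(\frac{x_*}2+\sum_{i\in I}\frac{x_i}{m_i+2}\Bigr)f(m)-\sum_er_e\,x(S)f(m^e).
\end{align*}
Thus $\nabla f=x_*\nabla_*f+\sum x_i\nabla_if$, which defines $\nabla_*$. A move $e=(S,b)$ transforms $x$ into a weight $x^e$ on $m^e$, in three steps:
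\begin{enumerate}
\item replace $x_b$ by $(1-\tau_b)x_b+\tau_b\,x(S)$ and $x_*$ by $(1-|S|/d)\,x_*$, then erase $S$;
\item if $m_b=2$, add the new weight of $b$ to that of $*$, and erase $b$;
\item replace the weights of the poles of $m^e$ by their average.
\end{enumerate}
We extend $\cA$ to functions of $(m,x)$ by the same formula as before, with $(m^e,x^e)$ in place of $m^e$. If $f$ vanishes on small signatures, so do $\cA f$ and $\nabla f$.

\begin{proposition}\label{prop:comm}
If $f$ vanishes on small signatures, then $\nabla\cA f=\cA\nabla f$.
\end{proposition}

\begin{proof}
Put $\eta=1-t_0$ and $\rho_j=\frac1{j+2}-\frac12$, and consider the derivations
\begin{gather*}
N=\sum_j\rho_jt_j\partial_j,\qquad D=\frac1\eta\sum_{l\geq1}(l+1)t_l\partial_{l-2},\\
B=N-UD,\qquad Z_j=\partial_j-u^{j+2}D .
\end{gather*}
We first claim that
\begin{equation}\label{eq:bracket}
[Z_j,B]=\rho_jZ_j-\frac{(j+1)U}\eta Z_{j-2}-\frac{u^{j+2}}\eta\sum_{l\geq1}\frac{2(l+1)}{l(l+2)}\,t_lZ_{l-2},
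\end{equation}
where the middle term is omitted for $j\leq0$. With the convention $\partial_{-2}=D$, so that $Z_{-2}=0$, we have
\begin{align*}
[\partial_j,B]&=\rho_j\partial_j-\frac{u^{j+2}}{j+2}D-\frac{(j+1)U}\eta\partial_{j-2},\\
[D,B]&=\frac1\eta\sum_{l\geq1}\frac{2(l+1)}{l(l+2)}t_l\partial_{l-2}-\frac1\eta\Bigl(\sum_{l\geq1}\frac{l+1}lt_lu^l\Bigr)D .
\end{align*}
Now $[Z_j,B]=[\partial_j,B]-u^{j+2}[D,B]+B(u^{j+2})D$. Substituting $\partial_l=Z_l+u^{l+2}D$, we get the right side of \eqref{eq:bracket}, plus $D$ multiplied by
\[
-\frac{u^{j+2}}2-\frac{(j+1)Uu^j}\eta+\frac{u^j}\eta\sum_{l\geq1}\frac{l+1}{l+2}t_lu^{l+2}+(j+2)u^{j+1}Bu .
\]
By the definitions of $u$ and $U$, the sum over $l$ equals $\eta u^2/2-U$. Moreover $Nu=U/(u\Delta)$ and $Du=(\eta-\Delta)/(\eta u\Delta)$, so $Bu=U/(\eta u)$. The last displayed expression therefore vanishes, and \eqref{eq:bracket} is proved.

\par\medskip
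Extend $f$ to families with entries $0$ by ignoring these entries. Attach to it the series $F$ such that $[K]F=(2g-3+|K|)!\,f(m)$ if $m(K)=4g-4$, and $[K]F=0$ otherwise. Let $\mathcal E=\partial_0-\sum t_j\partial_j$. The fact that entries $0$ are ignored is expressed by $\mathcal EF=(2g-2)F$. We have $\mathcal Eu=0$, $\mathcal EU=-U$ and $\mathcal E\eta=-\eta$, hence $[\mathcal E,B]=0$ and $[\mathcal E,Z_j]=Z_j$.

By \eqref{eq:Lagrange} and the first of these brackets, $(g-1-B)F$ is the series attached to $\cA f$. By \eqref{eq:Lagrange} again,
\[
[I\setminus\{i\}]Z_{m_i}F=(m_i+2)(d-1)!\,\nabla_if(m),\qquad[I]Z_0F=2\,d!\,\nabla_*f(m).
\]
By the second bracket, these formulas remain true if an entry $0$ is added and the argument of the factorial is increased by one.

Apply \eqref{eq:bracket} to $F$. Take the coefficient $[I\setminus\{i\}]$ with $j=m_i$, and then the coefficient $[I]$ with $j=0$. Writing $\nu'=\nu-g+1$, we obtain
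\begin{align*}
\nabla_i\cA f+\nu'\nabla_if&=\sum_{i\notin S}r_e(1-\tau_b\mathbf 1_{b=i})\nabla_if(m^e)+\sum_{i\in S}r_e\tau_b\nabla_bf(m^e),\\
\nabla_*\cA f+\nu'\nabla_*f&=\sum_er_e\Bigl(1-\frac{|S|}d\Bigr)\nabla_*f(m^e)+\sum_er_e\frac{|S|-1}d\tau_b\nabla_bf(m^e),
\end{align*}
where $\nabla_bf(m^e)$ means $\nabla_*f(m^e)$ if $m_b=2$. Multiplying by the weights and adding gives the result. Step (3) has no effect, because $\nabla_if(m^e)$ is the same for all poles $i$.
\end{proof}

\subsection{Supersolutions}$ $\par
Fix $\eps=1/100$. For $\gamma\geq0$ let $\phi_\gamma=\sigma^\gamma\exp(-\sigma^{-\eps})$, with $\phi_\gamma=0$ if $\sigma=0$. For a weighted signature, put
\begin{gather*}
\mu=x_*+\sum_{i\in I}x_i,\qquad R=\sum_{m_i>0}x_i^2,\qquad E=R+\frac{\mu^2}\sigma,\\
\Psi=\bigl(\mu^2\phi_{2g-2}+R\,\phi_{2g-1-2\eps}\bigr)^{1/2}.
\end{gather*}
For any function $\Phi$, let $\overline\Phi$ be equal to $\Phi$ on large signatures and to $0$ on small ones.

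\begin{proposition}\label{prop:super}
If $\sigma_0$ is large enough, then on large signatures:
\begin{enumerate}
\item[(i)] $\cA\overline{\phi}_g\leq-c\,\sigma^{-\eps}\phi_g$, and $\nabla_i\overline\phi_g\leq C\sigma^{g-1}$ for all $i\in I$;
\item[(ii)] $\sum_er_e\,x(S)^2\leq CE$, and $\cA\overline E\leq CE$;
\item[(iii)] $\cA\overline\Psi\leq-c\,\sigma^{-\eps}\Psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Phi^e$ for the value of $\Phi$ after the move $e$, and $\cG\Phi=\sum r_e(\Phi^e-\Phi)$. By Proposition \ref{prop:rates}(iii),
\begin{equation}\label{eq:V}
\cA=\cG+V,\qquad V=2ga+O(1/\sigma).
\end{equation}
If $\Phi\geq0$, then $\cA\overline\Phi\leq\cA\Phi$ on large signatures. Let $\zeta_i(e)$ be $1$ if $i\in S$, $\tau_i$ if $i=b$, and $0$ otherwise. Proposition \ref{prop:rates} gives
\begin{equation}\label{eq:zeta}
\sum_er_e\zeta_i^2=O\Bigl(\frac1{m_i+2}\Bigr),\qquad\sum_er_e\zeta_i\zeta_j=O(1/\sigma)\quad(i\neq j).
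\end{equation}

\par\smallskip
(i) Put $\xi=1-(\sigma^e/\sigma)^2\in[0,1]$. Then
\[
\sigma^2\xi=\sum_{j\in S}m_j^2+4(m_b-1)\leq C\sum_j\zeta_jm_j^2 .
\]
Note that $\sum m_j^2/(m_j+2)=4g-4+4an$. Proposition \ref{prop:rates}(ii) and (iv) give the first estimate below, and \eqref{eq:zeta} gives the other two:
\begin{equation}\label{eq:xi}
\sum_er_e\xi=4a+O(1/\sigma),\quad\sum_er_e\zeta_i\xi=O(1/\sigma),\quad\sum_er_e\xi^2=O(1/\sigma).
\end{equation}
The ratio $\phi_\gamma^e/\phi_\gamma$ lies in $[0,1]$ and equals $1-\frac12(\gamma+\eps\sigma^{-\eps})\xi+O(\xi^2)$. Hence
\begin{equation}\label{eq:phi}
\cG\phi_\gamma=\bigl(-2a\gamma-2a\eps\sigma^{-\eps}+O(1/\sigma)\bigr)\phi_\gamma .
\end{equation}
With \eqref{eq:V}, this gives the first inequality. Next,
\[
\nabla_i\phi_g=O(\phi_g/\sigma)+\sum_{i\in S}r_e(\phi_g-\phi_g^e)=O(\sigma^{g-1}),
\]
and replacing $\phi_g$ by $\overline\phi_g$ adds at most $C\sigma_0^g$.

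\par\smallskip
(ii) Put $y_i=x_i+x_*/d$, so that $\sum y_i\leq\mu$. Each pole has weight at most $\mu/p$, so $\sum y_i^2\leq R+C\mu^2/n$. We have
\[
\mu-\mu^e=\sum_{i\in S}y_i+\tau_bx_b-\tau_b\,x(S).
\]
This number and $x(S)$ both lie between $0$ and $\sum\zeta_iy_i$. By \eqref{eq:zeta}, it follows that $\sum r_e\,x(S)^2\leq CE$ and $\sum r_e(\mu-\mu^e)^2\leq CE$.

By Proposition \ref{prop:rates} and \eqref{eq:star}, the coefficients of $x_i$ and of $x_*$ in $-\cG\mu$ are, up to $O(1/\sigma)$,
\[
\frac{1+2a(m_i+1)-(1-2a)}{m_i+2}=2a\qquad\text{and}\qquad\Bigl(a+\frac12\Bigr)-\Bigl(\frac12-a\Bigr)=2a .
\]
Therefore
\begin{equation}\label{eq:mu}
\cG(\mu^2)\leq-4a\mu^2+CE .
\end{equation}
Since $\tau_b\leq2/3$, we also have
\[
R^e-R\leq-\sum_{i\in S,\ m_i>0}x_i^2-\bigl(1-(1-\tau_b)^2\bigr)x_b^2+2\tau_bx_b\,x(S)+\frac49\,x(S)^2 .
\]
We sum against $r_e$. By \eqref{eq:zeta} and the bound on $\sum y_i^2$, all terms other than the squares of weights of zeros contribute $O(\mu^2/\sigma)$. For a zero $i$, put $z=1/(m_i+2)\leq1/3$. Up to $O(1/\sigma)$, the coefficient of $-x_i^2$ is
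\[
\frac59z+4a(1-z)^2\geq a\Bigl(\frac{10}9z+4(1-z)^2\Bigr)\geq\frac{58}{27}\,a .
\]
Hence
\begin{equation}\label{eq:R}
\cG R\leq-\frac{21}{10}\,aR+C\mu^2/\sigma .
\end{equation}
Finally, $\mu^e\leq\mu$, and $1/\sigma^e-1/\sigma\leq C\xi/\sigma+4\xi^2$ whenever $m^e$ is large. With \eqref{eq:V}, \eqref{eq:xi} and \eqref{eq:R}, this gives $\cA\overline E\leq CE$.

\par\smallskip
(iii) Let $W$ be $\mu^2$ or $R$. We have $\mu^2-(\mu^e)^2\leq2\mu\sum\zeta_iy_i$ and $R-R^e\leq2\sum_{m_i>0}\zeta_ix_i^2$. The latter holds even when $b$ ceases to be a zero, because then $\tau_b\geq1/2$. As $0\leq\phi_\gamma-\phi_\gamma^e\leq C\xi\phi_\gamma$, it follows from \eqref{eq:xi} that
\[
\cG(W\phi_\gamma)\leq\phi_\gamma\,\cG W+W\,\cG\phi_\gamma+CW\phi_\gamma/\sigma .
\]
Observe also that
\begin{equation}\label{eq:EPsi}
E\,\phi_{2g-2}\leq\sigma^{2\eps-1}\Psi^2 .
\end{equation}
Since $\frac{21}{10}+2(2g-1-2\eps)>4g$, the estimates \eqref{eq:phi}, \eqref{eq:mu} and \eqref{eq:R} combine to give
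\[
\cG(\Psi^2)\leq\bigl(-4ga-2a\eps\sigma^{-\eps}+C\sigma^{-2\eps}\bigr)\Psi^2 ,
\]
with $C$ independent of $\sigma_0$. By concavity of the square root, $2\Psi\,\cG\Psi\leq\cG(\Psi^2)$. We conclude by \eqref{eq:V}.
\end{proof}

\subsection{The gradient estimate}$ $\par
In this subsection all functions are set to zero on small signatures. Only finitely many weighted signatures can be reached from a given one. On the large ones among them, $\cA$ is a triangular matrix with negative diagonal and nonnegative off-diagonal entries. Hence the operators
\[
P_t=e^{t\cA},\qquad\mathcal R=\int_0^\infty P_t\,dt=(-\cA)^{-1}
\]
are well defined and preserve positivity. They commute with $\nabla$ by Proposition \ref{prop:comm}. The next proof uses the semigroup interpolation of Bakry and \'Emery (see \cite{BGL}).

\begin{proposition}\label{prop:smooth}
Let $m$ be large, and assume that $|k|\leq1$ on all signatures with $\sigma\leq\sigma(m)$. Then, for $0<t\leq1$ and every weight $x$,
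\[
|\nabla P_tk(m,x)|\leq C\,t^{-1/2}E(m,x)^{1/2}.
\]
\end{proposition}

\begin{proof}
Put $\mathcal D(f)=\sum r_e(f^e-f)^2$. By Proposition \ref{prop:rates}(ii) and \eqref{eq:star},
\[
\nabla f=-\sum_er_e\,x(S)(f^e-f)+O(\mu/\sigma)f .
\]
By Cauchy--Schwarz and Proposition \ref{prop:super}(ii), $|\nabla f|^2\leq CE\,(\mathcal D(f)+f^2)$.

For $0\leq s\leq t$ let $f_s=P_{t-s}k$. Since $V$ is bounded, $|f_s|\leq C$ on the signatures considered. Now $\nabla P_tk=P_s\nabla f_s$ for every $s$. Integrating over $s$ and using Cauchy--Schwarz again, we get
\[
t^2\,|\nabla P_tk|^2\leq C\int_0^tP_sE\,ds\cdot\int_0^tP_s\bigl(\mathcal D(f_s)+f_s^2\bigr)\,ds .
\]
The first integral is at most $CtE$, by Proposition \ref{prop:super}(ii). The second is bounded, because $\frac d{ds}P_s(f_s^2)=P_s\bigl(\mathcal D(f_s)-Vf_s^2\bigr)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $k=-\cA f$, so that $f=\mathcal Rk$. By Proposition \ref{prop:super},
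\[
\mathcal R(\sigma^{-\eps}\phi_g)\leq C\phi_g,\qquad\mathcal R(\sigma^{-\eps}\Psi)\leq C\Psi .
\]
The first inequality gives $|f|\leq C\sigma^g$. Next, $\mathcal R=\int_0^1P_t\,dt+\mathcal RP_1$, so
\[
\nabla f=\int_0^1\nabla P_tk\,dt+\mathcal R(\nabla P_1k).
\]
By Proposition \ref{prop:smooth} and \eqref{eq:EPsi}, for $t\leq1$,
\[
|\nabla P_tk|\leq Ct^{-1/2}\sigma^{g-3/4}E^{1/2}\leq Ct^{-1/2}\sigma^{\eps-1/4}\Psi\leq Ct^{-1/2}\sigma^{-\eps}\Psi .
\]
Hence $|\nabla f|\leq C\Psi$. Take the weight equal to $1/p$ at each pole and to $0$ elsewhere. Then $\nabla f=\nabla_if$ for any pole $i$, and $\Psi\leq\sigma^{g-1}$.
\end{proof}

\section{Decay of the exponents}

\subsection{General properties}$ $\par
The first inequality below comes from the Weierstrass filtration, as in \cite{YZ} and \cite{Fou}. What matters for us is to keep the boundary terms.

\begin{proposition}\label{prop:ineq}
For a Teichm\"uller curve or a connected stratum of genus $g\geq1$, and for every singularity $i$,
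\[
\frac L{2g^2}+\sum_{S\ni i}\delta_S\leq\frac1{m_i+2},\qquad\delta_{\ess}\leq6L .
\]
\end{proposition}

\begin{proof}
Consider first a Teichm\"uller curve. Let $\psi$ be the pull-back of the cotangent class of $\overline{\mathcal M}_{g,1}$ by the map which forgets all points except $i$. The difference $\psi_i-\psi$ is the sum of the boundary divisors on which $i$ lies on a rational tail. By \eqref{eq:degrees},
\[
\frac{\deg\psi}\chi=\frac1{m_i+2}-\sum_{S\ni i}\delta_S .
\]
Filter the Hodge bundle by the generic order of vanishing at $i$. The $j$-th graded piece is a line bundle with a nonzero map to the $k_j$-th power of the cotangent line, where $k_j\leq2j-1$ is the $j$-th Weierstrass gap. Thus $0\leq\deg\lambda\leq(\sum k_j)\deg\psi\leq g^2\deg\psi$, which is the first inequality. The second follows from Noether's formula $12\deg\lambda=\deg\kappa+\chi\delta_{\ess}$ for the unpointed family, where $\deg\kappa\geq0$ (and $\kappa=0$ in genus one).

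\par\medskip
Consider now a stratum, possibly with marked points. The integer points of bounded area form a finite $\mathrm{SL}(2,\Z)$-invariant set of pillow-tiled surfaces. After rescaling, they equidistribute as the bound on the area tends to infinity (see \cite{EO}). Averaging over $\mathrm{SL}(2,\R)/\mathrm{SL}(2,\Z)$ exhibits the Masur--Veech measure as a weak limit of convex combinations of measures of Teichm\"uller curves. By \S\ref{ss:cyl}, $L$ is the integral of a bounded continuous function, while $\delta_S$ and $\delta_{\ess}$ are integrals of nonnegative lower semicontinuous functions. So both inequalities pass to the limit.
\end{proof}

\subsection{Strata}$ $\par
Let $(H_g)$ be the statement that $w\asymp\sigma^g$ on large signatures of genus $g$. It holds for $g=0$. We prove it by induction, together with Theorem \ref{thm:strata}.

\begin{proposition}\label{prop:rec}
Let $g\geq1$, and assume $(H_h)$ for all $h<g$. Then, for large signatures of genus $g$:
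\begin{enumerate}
\item[(i)] $\delta_S\,w(m)=\sum_br_{(S,b)}\,\overline w(m^{(S,b)})+\theta_S$, where $\theta_S\geq0$ and $\sum_S\theta_S\leq C\sigma^{g-1}$;
\item[(ii)] $\delta_{\ess}\,w(m)\geq c\,\sigma^{g-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $e=(S,b)$ be a move with $m^e$ large. We use \eqref{eq:Goujard} and the relation $(j+1)v(j)=\pi^2j\,v(j-2)$. If $|S|=2$, the corresponding pocket contributes $r_ew(m^e)$ to $\delta_Sw(m)$. If $|S|>2$, the dumbbell at $b'\in S$ contributes
\[
(m_{b'}+1)(m_b+1)\,\frac{(|S|-3)!\,(d-|S|-1)!}{(d-1)!}\,w(m^e).
\]
Since $\sum_{b'\in S}(m_{b'}+1)=|S|-2$, the total is again $r_ew(m^e)$.

Thus $\theta_S$ is the contribution of the remaining cylinders of type $S$. A move with $m^e$ small contributes $O(r_e)$. Except for finitely many $m$, such a move has $|S|>n/2$, so by \eqref{eq:moments} these moves contribute $O(1)$ in all.

It remains to treat configurations which contain an inessential cylinder and are neither pockets nor dumbbells. An inessential cylinder separates, which excludes graphs (b). In a graph (a), one side of the cylinder is a piece $\ominus$ of genus zero. As there is also a piece $\oplus$, the other piece $\ominus$ has genus $h<g$. In a graph (c), there is a piece $\oplus$ or a nonseparating cylinder, so the piece $\ominus$ has genus $h<g$ as well.

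Consider graphs (a). Let $n_1$ and $n_2$ be the numbers of singularities of the two pieces $\ominus$, including the one on the boundary of each. The other singularities are bounded in number and in order. The order of a distinguished point is that of the original singularity, lowered by a bounded amount. Hence the products of the factors $v$ for $m$ and for the two pieces agree up to a bounded factor. There are $O(n!/(n_1!\,n_2!))$ ways to distribute the labels. Summing the cone angle over the choice of the boundary label in the $j$-th piece gives $O(n_j)$. After these choices, boundedly many configurations remain. By \eqref{eq:Goujard} and $(H_h)$, the total contribution is at most
\[
C\,\frac{n!}{(d-1)!}\sum_{h<g}\ \sum_{n-C\leq n_1+n_2\leq n}n_1^{-2}\,n_2^{2h-2}\,\sigma^h=O(\sigma^{g-1}/n).
\]
For graphs (c) the same estimate holds, without the first piece.

\par\medskip
(ii) We keep only the graphs (b) made of one cylinder and one piece $\ominus$. The cylinder is essential. The stratum of the piece has genus $g-1$ and dimension $d-2$, and its value of $\sigma$ is $\sigma(m)+O(1)$. By \eqref{eq:Goujard} and $(H_{g-1})$, each such configuration contributes $\asymp M\sigma^{g-1}/n^2$.

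The two boundary loops can be based at any two distinct zeros $b$ and $b'$, and then $M\asymp m_bm_{b'}$. They can also be based at a single zero with $m_b\geq3$. In that case the distinguished point has order $m_b-4$, so $M\asymp m_b$. The angle $m_b\pi$ outside the cylinder is split into two positive multiples of $\pi$, which gives at least $(m_b-1)/2$ configurations. All of these occur, by \cite{MZ}. The sum of the constants $M$ is therefore at least $c\bigl((\sum_{m_b>0}m_b)^2-4n\bigr)\asymp n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
Assume $(H_h)$ for $h<g$, and let $m$ be large of genus $g$. By \eqref{eq:EKZ} and Proposition \ref{prop:rec}(i), $\cA\overline w=(6L-\delta_{\ess})w-\sum\theta_S$. With Proposition \ref{prop:ineq} we get, for every pole $i$,
\begin{equation}\label{eq:loop}
|\cA\overline w|\leq6Lw+C\sigma^{g-1},\qquad\frac{Lw}{2g^2}\leq\Bigl(1-\sum_{S\ni i}\delta_S\Bigr)w\leq\nabla_i\overline w .
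\end{equation}
For $s\geq\sigma_0$, let $M(s)$ be the least $M\geq0$ such that $Lw\leq M\sigma^{g-1}$ on the finitely many large signatures with $\sigma\leq s$. If $\sigma_0\leq s_1\leq s$, then on these signatures
\[
|\cA\overline w|\leq\bigl(6M(s_1)+6s_1^{-1/4}M(s)+C\bigr)\,\sigma^{g-3/4}.
\]
Proposition \ref{prop:key} and the second part of \eqref{eq:loop} give
\[
M(s)\leq C_1\bigl(M(s_1)+s_1^{-1/4}M(s)+1\bigr),
\]
where $C_1$ is independent of $s$ and $s_1$. Fixing $s_1\geq(2C_1)^4$ shows that $M(s)$ is bounded. Applying Proposition \ref{prop:key} once more, we obtain
\begin{equation}\label{eq:upper}
Lw\leq C\sigma^{g-1},\qquad w\leq C\sigma^g,\qquad\nabla_i\overline w\leq C\sigma^{g-1}.
\end{equation}

In the other direction, Propositions \ref{prop:ineq} and \ref{prop:rec}(ii) give $Lw\geq c\,\sigma^{g-1}$, hence $\nabla_i\overline w\geq c\,\sigma^{g-1}$ by \eqref{eq:loop}. By Proposition \ref{prop:super}(i), there is $c'>0$ such that $f=\overline w-c'\overline\phi_g$ satisfies $\nabla_if\geq0$ for all poles $i$. This says that $f(m)\geq\sum_{i\in S}r_ef(m^e)$, so $f\geq0$ by induction on $n$.

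We have proved that $w\asymp\sigma^g$, which is $(H_g)$, and that $Lw\asymp\sigma^{g-1}$. Hence $L\asymp1/\sigma$. Since $L/g\leq\lambda_1\leq L$, the theorem holds for large signatures. On each of the finitely many remaining components, $0<\lambda_1\leq1$ by \cite{Tr}.
\end{proof}

\subsection{Loci of covers}$ $\par
The base of a locus of covers may have genus zero. In that case we set two poles aside. A cylinder is then said to be of type $S$ if its core curve bounds a disc which avoids these two poles and contains exactly the singularities in $S$.

\begin{corollary}\label{cor:base}
Consider a stratum of any genus with large signature, and with any number of marked points. Let $i$ be a pole which was not set aside, and let $l\neq i$ be a singularity or a marked point. Then
\[
0\leq1-\sum_{S\ni i}\delta_S\leq\frac C\sigma,\qquad\sum_{S\ni i,l}\delta_S\leq\frac C\sigma\cdot
\]
\end{corollary}

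\begin{proof}
A marked point can only cut a cylinder into two, whose areas add up. So we may forget all marked points other than $l$.

Assume first that none is left. In genus zero, \eqref{eq:genus0} shows that $\delta_S=\beta_S$ for the family obtained by deleting the two poles set aside, and we apply Corollary \ref{cor:beta}. In positive genus, the first claim follows from \eqref{eq:loop}, \eqref{eq:upper} and $(H_g)$. The second follows from Propositions \ref{prop:rec}(i) and \ref{prop:rates}(i), since $\overline w(m^e)\leq Cw(m)$.

Now let $l$ be a marked point. Consider a pocket or a dumbbell of type $S$ in the unmarked stratum. By \eqref{eq:Goujard}, the part of its contribution for which $l$ lies in the outer piece $\ominus$ is the fraction $(d-|S|)/d$. So, in terms of the unmarked stratum, the sum to be estimated is at most $\sum_{S\ni i}\delta_S|S|/d+\sum_S\theta_S/w$, with $\theta_S=0$ in genus zero. The first term is $O(1/\sigma)$ by the case already treated, and the second by Proposition \ref{prop:rec}(i).
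\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
The genus of the base is at most $g$, and $\lambda_1\leq1$, so we may assume that $\sigma$ is large in terms of $g$. Let $\ell$ be the degree of $\pi$. For each singularity or marked point $l$ of the base, let $\ell\alpha_l$ be the total ramification above $l$. By Riemann--Hurwitz, $\sum\alpha_l\leq2g$. We can therefore choose a pole $i$, not set aside, with $\alpha_i\leq2g/(p-2)\leq1/4$. It has between $\ell/2$ and $\ell$ unramified preimages, and these are poles of $\pi^*q$.

\par\medskip
Take a Teichm\"uller curve in the locus, and pass to a finite cover as in \S\ref{ss:cyl} for both $X$ and $Y$. At a cusp, consider a cylinder of $X$ of type $S\ni i$, and the disc bounded by its core curve. A component of degree $k\geq2$ of the preimage of this disc carries ramification at least $k-1\geq k/2$. Hence at least $\ell(1-2\alpha(S))$ components have degree one, where $\alpha(S)=\sum_{l\in S}\alpha_l$. Each of them is a disc around an unramified preimage of $i$. It is bounded by the core curve of an isometric lift of the cylinder, which receives the same number of Dehn twists.

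Apply the first inequality of Proposition \ref{prop:ineq} to $Y$ at each unramified preimage of $i$, add, and divide by $\ell$. If $L$ refers to $Y$ and $\delta_S$ to $X$, we get
\[
\frac L{4g^2}+\sum_{S\ni i}\max\bigl(1-2\alpha(S),0\bigr)\,\delta_S\leq1 .
\]
The locus is a finite cover of the stratum with marked points. So the limiting argument of Proposition \ref{prop:ineq} applies, and this inequality holds for the locus itself. By Corollary \ref{cor:base},
\[
\frac L{4g^2}\leq1-\sum_{S\ni i}\delta_S+2\alpha_i+2\sum_{l\neq i}\alpha_l\sum_{S\ni i,l}\delta_S\leq\frac C\sigma\cdot\qedhere
\]
\end{proof}

The fully degenerate loci of \cite{GH} are covers of strata of genus zero with three branch points. With four branch points, the decay can be computed exactly.

\begin{proposition}
Consider a locus of covers of a stratum $\cQ(m)$ of genus zero, unramified outside a set $T$ of four singularities. Let $L_0$ be the sum of the exponents of the pillow-tiled surface with the same monodromy. Then
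\[
\lambda_1+\dots+\lambda_g=L_0\int_0^1\prod_{l\notin T}(1+m_lx)\,dx .
\]
\end{proposition}

\begin{proof}
Let $T=\{1,2,3,4\}$. Over a Teichm\"uller curve in the locus, the family of covers is pulled back from the Teichm\"uller curve of the pillow-tiled surface. The latter is an unramified cover of $\mathcal M_{0,4}$, which has Euler characteristic $-1$. By \eqref{eq:degrees}, $\chi L$ is therefore $L_0$ times the degree of the cross-ratio of $T$. Counting the preimages of a boundary point gives $L=L_0\sum\delta_S$, where the sum is over the cylinders separating $\{1,2\}\subset S$ from $\{3,4\}$.

In genus zero, the total area Siegel--Veech constant is the same for the stratum and for all its Teichm\"uller curves \cite[Thm.~3]{EKZ}. Each $\delta_S$ is lower semicontinuous, so each of them converges in the limiting argument of Proposition \ref{prop:ineq}. The equality thus holds for the locus, and we conclude by \eqref{eq:genus0} and Proposition \ref{prop:birthday}.
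\end{proof}

For example, take the double covers of $\cQ(1^k,-1^{k+4})$ branched at four poles. The pillow-tiled surface is a flat torus, so $L_0=1$, and we recover the wind-tree diffusion rate of Delecroix and Zorich \cite{DZ}:
\[
\lambda_1=\int_0^1(1-x^2)^k\,dx=\frac{(2k)!!}{(2k+1)!!}\sim\frac{\sqrt{\pi/2}}{\sigma}\cdot
\]

\end{document}
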